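\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\SH}{\mathit{SH}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\mld}{\mathrm{mld}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\rmax}{\widetilde{\max}}

\begin{document}
\title{Dilations on Milnor fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

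\begin{abstract}
The $q$-intersection numbers of Seidel and Solomon, and their $q$-Picard-Lefschetz formula, require a dilation in symplectic cohomology. We show that the Milnor fibre of an isolated hypersurface singularity of dimension at least two has a dilation exactly when the singularity is compound Du Val. It has a higher dilation exactly when the singularity is canonical. The order of that dilation is at most the dimension minus the minimal log discrepancy. Equality holds for weighted homogeneous singularities, and for all canonical singularities of dimension two or three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In outline, the background is as follows. Take a Liouville manifold $M$ of dimension $2n$, with trivialized canonical bundle. A \emph{dilation} is a class in $\SH^1(M)$ which the BV operator sends to the unit. Seidel and Solomon showed that such a class refines the intersection number of suitably decorated Lagrangian submanifolds to a function $L_0 \bullet_q L_1$, and that Dehn twists obey the rule \cite[Theorem 5.6]{SS}
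\begin{equation} \label{eq:pl}
\tau_V(L_0) \bullet_q L_1 = L_0 \bullet_q L_1 + (-1)^{n+1} q^{-1} (L_0 \bullet_q V)(V \bullet_q L_1).
\end{equation}
At $q=1$ this is the Picard-Lefschetz formula, which is valid in every Milnor fibre. The refinement depends on having a dilation. Among Milnor fibres, \cite{SS} supplies one for the $(A_m)$ singularities with $n \geq 3$, and for $T^*S^2$. We determine the exact range in which the theory applies.

Throughout, $p: (\C^{n+1},0) \to (\C,0)$ has an isolated critical point, $n \geq 2$, and $M_p$ is its Milnor fibre. Coefficients are in a field $\K$ of characteristic zero. Recall that $p$ is \emph{compound Du Val} if its restriction to some smooth three-dimensional germ is a surface singularity of type $A$, $D$ or $E$.

\begin{theorem} \label{th:cdv}
$M_p$ admits a dilation if and only if $p$ is compound Du Val. In particular, \eqref{eq:pl} holds in the Milnor fibre of every isolated compound Du Val singularity.
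\end{theorem}

This is the first case of a more general result. A dilation forces the unit to vanish in $S^1$-equivariant symplectic cohomology. Zhou \cite{Zh} and Li \cite{Li1} took that vanishing as the definition of a weaker structure (a $k$-dilation for some $k$ or, equivalently, a cyclic dilation with $h=1$). The smallest possible $k$ is the \emph{order of dilation} $\ord(M) \in \{0,1,\dots,\infty\}$. Dilations in the original sense exist precisely when $\ord(M) \leq 1$. On the algebro-geometric side, write $\mld(p)$ for the minimal log discrepancy of $p^{-1}(0)$ at the origin. The singularity is canonical (equivalently, rational) precisely when $\mld(p) \geq 1$.

\begin{theorem} \label{th:main}
$\ord(M_p)$ is finite if and only if $p$ is canonical. In that case,
\begin{equation} \label{eq:order}
\ord(M_p) \leq n - \mld(p).
\end{equation}
Equality holds if $p$ is weighted homogeneous. It also holds if the right hand side is at most $2$, hence always when $n \leq 3$.
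\end{theorem}

It is natural to expect equality in \eqref{eq:order} for every canonical singularity. We do not prove that. Only finiteness is needed for the known applications in \cite{Li1}, which now give:

\begin{corollary}
If $p$ is canonical, then $M_p$ contains no closed exact Lagrangian $K(\pi,1)$, and its wrapped Fukaya category is exact Calabi-Yau. \qed
\end{corollary}

Let us compare this with earlier work. Seidel \cite{Se} constructed dilations when the Hessian of $p$ has rank at least $3$. He excluded them for non-simple surface singularities, and for singularities of multiplicity at least $3$. The wrapped Fukaya categories of simple singularities were computed by Etg\"u-Lekili \cite{EL} and Lekili-Ueda \cite{LU}; Zhou \cite{Zh} credits the former with dilations on the surfaces of type $A$ and $D$. The closest precursor of Theorem \ref{th:main} is Zhou's computation of the order for Fermat singularities, and for a number of other Brieskorn singularities \cite{Zh} (the cubic threefold also appears in \cite{Li1}). We use his Fermat case as an input.

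Li conjectured that double suspensions of invertible polynomials admit dilations \cite[Conjecture 5.1]{Li2}. That is a special case of Theorem \ref{th:cdv}. He also conjectured that Milnor fibres of log Kodaira dimension $-\infty$ have finite order \cite[Conjecture 5.2]{Li2}. For weighted homogeneous $p$, where the Milnor fibre is an affine variety, this hypothesis implies that $p$ is canonical. Theorem \ref{th:main} therefore proves the conjecture in that setting, and shows what the right hypothesis is for a general germ. Discrepancies enter through McLean's work on Reeb orbits \cite{Mc1}, which yields \eqref{eq:order} once finiteness is known.

The main difficulty is to produce the dilation, and we do so indirectly. The singularity $P = p(x) + z_1^N + \cdots + z_r^N$ has finite order for $r \gg N$, whatever $p$ is, because of its Fermat part. If $p$ is canonical and $N$ is large, an index estimate (Section \ref{sec:reeb}) shows that the orbits which kill the unit in $M_P$ are too short to wind around in the $z$-directions. They must therefore already do so in $M_p$ (Section \ref{sec:basic}). For the converse, we use holomorphic discs to bound the volume of the Milnor fibre as it degenerates (Section \ref{sec:discs}). Lower bounds for the order are the subject of Sections \ref{sec:weighted} and \ref{sec:cdv}.

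\section{The formal setup} \label{sec:formal}

Let $U$ be a connected Liouville domain of dimension $2m$, with trivialized canonical bundle. We use no twisting of signs, so $[\alpha] = 0$ in the notation of \cite{SS}. For each $\tau>0$ which is not a Reeb period, one has the Floer complex $\CF^*(\tau)$ of a Hamiltonian of slope $\tau$. Its equivariant version is $\CF^*_\eq(\tau) = \CF^*(\tau) \otimes \K[u^{-1}]$, with differential $d + u\delta + \cdots$, see \cite[Remark 3.4]{SS}. Let $C$ be the limit of $\CF^*(\tau)$ as $\tau \to \infty$. The constant orbits form a subcomplex $C_0$, which computes $H^*(U)$ and on which the higher operations vanish. Write $C_+ = C/C_0$. For any of these complexes, $F^k$ denotes the part of the equivariant complex involving only $1,\dots,u^{-k}$. There are connecting maps
\begin{equation} \label{eq:connecting}
\partial: H^{-1}(F^k C_+) \longrightarrow H^0(F^k C_0) = \bigoplus_{0 \leq j \leq k} u^{-j} H^{2j}(U).
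\end{equation}

\begin{definition}[\cite{Zh}]
$U$ has a \emph{$k$-dilation} if $1$ lies in the image of \eqref{eq:connecting}. It has a \emph{$k$-semi-dilation} if the image contains an element whose $j=0$ component is $1$. The order $\ord(U)$ is the least $k$ for which there is a $k$-dilation.
\end{definition}

A $0$-dilation means $\SH^*(U) = 0$, and a $1$-dilation is a dilation. We also need the first Gutt-Hutchings capacity $c(U)$. This is the infimum of those $\tau$ for which the unit vanishes in $\HF^0_\eq(\tau)$. It is finite if and only if $\ord(U)$ is. Here are the properties we will use.

\begin{itemize}
\item[(A)] Existence of a $k$-(semi-)dilation is invariant under Liouville deformation, and passes to exactly embedded subdomains. A $k$-dilation exists if and only if there is an $x \in H^{-1}(C_+[u^{-1}])$ with $\partial x = 1$ and $u^{k+1}x = 0$ \cite[Sections 2--3]{Zh}.
\item[(B)] If the fibre of a Lefschetz fibration has a $k$-semi-dilation, then so does the total space \cite[Section 3]{Zh}. This extends \cite[Proposition 7.3]{SS}.
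\item[(C)] For $r > N$, the Milnor fibre of $z_1^N + \cdots + z_r^N$ has order $N-1$ \cite[Theorem A]{Zh}.
\item[(D)] If $\ord(U)<\infty$, then $U$ is $(1,\Lambda)$-uniruled for some $\Lambda$ \cite[Section 3]{Zh}. This property passes, with the same $\Lambda$, to exactly embedded subdomains \cite{Mc2}. For a Stein domain, it implies that a proper holomorphic disc of area at most $\Lambda$ goes through each interior point.
\item[(E)] $c$ is monotone under exact embeddings. If the Reeb flow is nondegenerate, the cone of $\CF_\eq^*(\tau) \to \CF_\eq^*(\tau')$ is filtered by the Reeb orbits with period in $(\tau,\tau')$. An orbit $\gamma$ contributes either nothing, or a copy of $\K$ in degree $m - \mu_\CZ(\gamma)$ \cite{GH}.
\end{itemize}

Write $B(\delta) = \{\pi|z|^2 \leq \delta\} \subset \C^r$. The next two lemmas will allow us to pass from a total space back to its fibre.

\begin{lemma} \label{th:product}
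Let $F$ be a Liouville domain. If $F \times B(\delta)$ embeds exactly into $U$, and $c(U) < \delta$, then $\ord(F) < \infty$.
\end{lemma}

\begin{proof}
Round off the corners of the product very slightly, obtaining a Liouville domain $V$ with $c(V) \leq c(U)$. The radial function of $V$ is bounded above by $R_F + \pi|z|^2/\delta$, up to a factor as close to $1$ as we like. Here $R_F$ is the radial function of $F$. Choose generic $c(U) < \tau < \tau' < \delta$. A Hamiltonian of slope $\tau$ for $V$ is then, up to a constant, bounded above by the split Hamiltonian
\[
H_F + \tau' \pi |z|^2/\delta,
\]
where $H_F$ has slope $\tau'$. Hence there is an equivariant continuation map, preserving units, from the Floer complex of the former to that of the latter. (Continuation maps between radial and split Hamiltonians are the basis of the K\"unneth theorem \cite{Oa}. See \cite[Section 3]{Zh} for the equivariant case, and \cite{Gr} for a general framework.) So the unit vanishes equivariantly for the split Hamiltonian.

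Its second summand generates less than one full rotation, so the only orbit in $\C^r$ is the origin, in degree $0$. For split auxiliary data, all the Floer solutions which define the equivariant differential have constant second component, and are regular in that direction. The equivariant complex is therefore that of $H_F$.
\end{proof}

\begin{lemma} \label{th:thin}
Let $Q \to B(\delta)$ be a smooth fibre bundle, and $\vartheta$ a one-form on $Q$ which makes each fibre into a Liouville domain. Let $\theta_B$ be the pullback of the standard Liouville form of the ball. Given $\delta'<\delta$, for all small $\nu>0$ there is an exact embedding of $F' \times B(\delta')$ into $(Q,\theta_B + \nu\vartheta)$, where $F'$ is a rescaled copy of the central fibre.
\end{lemma}

\begin{proof}
Moser's argument with parameters identifies the completions of all fibres. After shrinking by the Liouville flow, we get a fibre-preserving embedding $F \times B(\delta) \to Q$, where $F$ is a rescaled central fibre. The pullback of $\vartheta$ is $\theta_F + df + \sigma$, with $\sigma$ vanishing along the fibres. For $s \in [0,1]$, the derivative of $\theta_B + \nu\theta_F + s\nu\sigma$ has the block form
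\[
\omega_s = \begin{pmatrix} d\theta_B + O(\nu) & O(\nu) \\ O(\nu) & \nu\, d\theta_F \end{pmatrix}.
\]
This is nondegenerate for small $\nu$. Consider the Moser equation $i_Y\omega_s = -\nu\sigma$. Its vertical part bounds the vertical component of $Y$ by a constant times the horizontal one. Its horizontal part then gives $Y = O(\nu)$. So, for small $\nu$, the flow of $Y$ is defined up to time $1$ on any given compact subset of the interior. This gives the embedding.
\end{proof}

\section{The geometric setup} \label{sec:geometric}

By finite determinacy, we may assume that $p$ is a polynomial. Its Milnor fibre is the Stein domain $p^{-1}(t) \cap \bar B$, for a small ball $B$ and $0<|t| \ll 1$. It is graded by the residue form $\Omega = dx_0 \wedge \cdots \wedge dx_n/dp$. We normalize $d^c$ so that $d^c \log|z|^2$ integrates to $1$ around the unit circle. We write $\rmax$ for a regularized maximum, which agrees with the maximum when its arguments differ by more than $1$.

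We will use the following standard observation \cite{CE}. Let $V$ be a Stein domain with strictly plurisubharmonic defining function $\rho \leq 0$, and $\Phi$ any strictly plurisubharmonic function on $V$. Suppose that $U \subset \mathrm{int}(V)$ is a Liouville domain for $d^c\Phi$. Then $U$ is a subdomain of a Liouville deformation of $V$. Indeed, $\rmax(\Phi, C(\rho+\epsilon))$ agrees with $\Phi$ on $U$ and with $C(\rho + \epsilon)$ near $\partial V$, if $\epsilon$ is small and $C$ is large. One then interpolates linearly.

A polynomial is \emph{weighted homogeneous} with weights $q_i \in \Q_{>0}$ if all its monomials have weight $1$.

\begin{lemma} \label{th:embed}
(i) If $p'$ occurs in arbitrarily small deformations of $p$, then $M_{p'}$ embeds exactly into a Liouville deformation of $M_p$.

(ii) Suppose that all monomials of $p$ have weight $\geq 1$, for weights which admit a weighted homogeneous isolated singularity. Then there is such a singularity $g$ for which $M_g$ embeds in the same sense.
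\end{lemma}

\begin{proof}
Part (i) is \cite[Lemma 9.9]{Ke}. For (ii), let $g_0$ be a weighted homogeneous isolated singularity. For small generic $s$, the weight $1$ part $g$ of $\tilde p = p + sg_0$ has an isolated singularity. As $\epsilon \to 0$, the polynomials $\epsilon^{-1}\tilde p(\epsilon^{q_0}x_0,\dots,\epsilon^{q_n}x_n)$ converge to $g$. Hence, for small generic $t$ and small $\epsilon$, the Stein domain $\tilde p^{-1}(\epsilon t) \cap \bar B$ contains a sublevel set of $\sum \epsilon^{-2q_i}|x_i|^2$ which is a small deformation of $M_g$. That Stein domain is itself a deformation of $M_p$, so the observation above applies.
\end{proof}

\begin{lemma} \label{th:section}
Let $P(x,z)$ be an isolated singularity, such that $p(x) = P(x,0)$ is a weighted homogeneous isolated singularity. If $M_p$ has a $k$-semi-dilation, then so does $M_P$.
\end{lemma}

\begin{proof}
After Morsification, projection to $z$ makes the Milnor fibre of $p + z^N$ into a Lefschetz fibration with fibre $M_p$ (compare \cite[Example 2.13]{Se}). By repeated use of (B), the Milnor fibre of $p + \sum z_j^N$ has a $k$-semi-dilation. This polynomial is the $s=0$ member of the family $P(x,sz) + \sum z_j^N$. For $s \neq 0$, the members are equivalent to $P + s^{-N}\sum z_j^N$, hence to $P$ if $N$ is large. Apply Lemma \ref{th:embed}(i).
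\end{proof}

We need two results about discrepancies.

\begin{itemize}
\item[(F)] Let $X$ be a normal local complete intersection, and $D \ni 0$ a normal Cartier divisor. Let $Z$ be a nonnegative combination of subschemes, none of which contains $D$. Then $\mld(0;X,D+Z) = \mld(0;D,Z|D)$ \cite{EM}.
\item[(G)] Let $p$ be canonical (so its link has $H^1(\cdot\,;\Q) = 0$). For a Reeb orbit $\gamma$ on the link, with linearized return map $R_\gamma$, set $\mu^-(\gamma) = \mu_\CZ(\gamma) - \frac12\dim\ker(R_\gamma - 1)$. Then every contact form satisfies
\[
\inf_\gamma\, (\mu^-(\gamma) + n-3) \leq 2(\mld(p) - 1),
\]
and some contact form achieves equality \cite[Theorem 1.1]{Mc1}.
\end{itemize}

\begin{lemma} \label{th:upper}
If $p$ is canonical and $\ord(M_p)$ is finite, then \eqref{eq:order} holds.
\end{lemma}

\begin{proof}
Put $k = n - \mld(p)$, and take a form which achieves equality in (G). Its orbits satisfy $n - \mu^- \leq 2k-1$. Up to any given period, the same bound holds for $n - \mu_\CZ$ after a small nondegenerate perturbation. By (E), $H^*(C_+[u^{-1}])$ vanishes in degrees $>2k-1$. If $\partial x = 1$, then $u^{k+1}x$ has degree $2k+1$, hence is zero. Apply (A).
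\end{proof}

\section{Reeb flows near a singular point} \label{sec:reeb}

This section gives a variant of McLean's index computation \cite{Mc1}. It is less precise, since it concerns only mean indices. In exchange, the contact form comes from an explicit K\"ahler potential, which will give us control over the size of the filling.

Let $X$ be an isolated hypersurface singularity of dimension $m$, with residue form $\Omega$. Take a resolution $Y \to X$ which is an isomorphism away from $0$, and whose exceptional divisor $E = \bigcup E_i$ has simple normal crossings. The log discrepancies $A_i$ are defined by saying that $\Omega$ vanishes to order $A_i - 1$ along $E_i$. Suppose that all $A_i>0$, and that we are given $w_i>0$ such that $-\sum w_iE_i$ is relatively ample.

Choose hermitian metrics on the bundles $\mathcal{O}(E_i)$, and let $\ell_i = \log|s_i|^2$, where $s_i$ is the canonical section. The forms $dd^c\ell_i$ extend smoothly over $E$. We can arrange that, over a small closed ball $\bar B$ around $0$, all $\ell_i \leq 0$ and the function
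\[
\varphi = \textstyle\sum_i w_i \ell_i
\]
has the property that $dd^c\varphi$ extends to a K\"ahler form $\omega_Y$.

Put $a = 2\sum w_i$. For a small constant $\kappa>0$ and a large parameter $L$, consider
\begin{equation} \label{eq:psi}
\Psi = \varphi + \frac{\kappa}{2L}\sum_i \ell_i^2 \qquad \text{on } \{\varphi \geq -8aL\} \cap \bar B.
\end{equation}
On that region, the $\ell_i/L$ are bounded independently of $L$. We have
\begin{equation} \label{eq:ddc}
dd^c\Psi = \sum_i \Big(w_i + \frac{\kappa\ell_i}{L}\Big) dd^c\ell_i + \frac{\kappa}{L} \sum_i d\ell_i \wedge d^c\ell_i.
\end{equation}
Take $\kappa$ so small that the coefficients in the first sum are at least $w_i/2$, and that this sum is at least $\omega_Y/2$. Then $\Psi$ is strictly plurisubharmonic, and we set $\theta = d^c\Psi$.

Fix a smooth function $\chi$ on $\R$, which is zero on $[-1,\infty)$, has negative derivative elsewhere, and satisfies $\chi(-2) = 1$. Define
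\[
h = -L\textstyle\sum_i \chi(\ell_i/L), \qquad S = \{h = -L\}.
\]
On $S$ we have $-aL \leq \varphi \leq -L \min_i w_i$. Its inner side $\{h \leq -L\}$ is a neighbourhood of the singular point, and contains $\{\varphi \leq -aL\}$.

The \emph{phase} of a Lagrangian subspace of $TX$ is $\frac{1}{2\pi}\arg\Omega$, evaluated on a basis. For a Lagrangian subspace of the contact distribution on a hypersurface, we first add the Reeb direction and then take the phase.

\begin{proposition} \label{th:rate}
Let $0<\lambda < \min_i A_i/w_i$. For large $L$, the set $S$ is a smooth hypersurface along which the Liouville field of $\theta$ points outwards. Under the linearized Reeb flow of $\theta|S$, the phase of every Lagrangian subspace of the contact distribution increases at a rate greater than $\lambda$.
\end{proposition}

\begin{proof}
Let $G = L\,dd^c\Psi$, and define $v$ by $i_vG = -dh$. The first claim amounts to $\theta(v)>0$ on $S$, and then the Reeb field is $v/\theta(v)$. Under the flow of $v$, the phase of a Lagrangian subspace with basis $e$ changes at the rate
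\begin{equation} \label{eq:phase}
\frac{1}{2\pi}\, \mathrm{Im}\, \frac{(\mathcal{L}_v\Omega)(e)}{\Omega(e)}.
\end{equation}
So we must also show that \eqref{eq:phase} exceeds $\lambda\theta(v)$. Suppose that one of the two inequalities fails at points $y_L \in S$, for a sequence $L \to \infty$. We will pass to subsequences without further mention.

The $y_L$ converge to a point of $E$. Choose holomorphic coordinates $\zeta_1,\dots,\zeta_m$ there, and number the components through that point so that $E_i = \{\zeta_i = 0\}$ for $i \in I$. Put $\rho_i = \min(L^{-1/2},|\zeta_i(y_L)|)$ for $i \in I$, and $\rho_i = L^{-1/2}$ for the other coordinates. Introduce rescaled coordinates by
\[
\zeta_i = \zeta_i(y_L) + \rho_i\xi_i, \qquad |\xi_i| < \textstyle\frac12.
\]
We may assume that $L^{1/2}\rho_i \to \sigma_i \in [0,1]$ for every coordinate. For $i \in I$, we may also assume that
\[
\rho_i/\zeta_i(y_L) \to \beta_i \ \text{ with } |\beta_i| \leq 1, \qquad \ell_i(y_L)/L \to \tau_i \in [-2,0].
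\]
If $\sigma_i = 0$, then $i \in I$ and $|\beta_i| = 1$. If $\tau_i<0$, then $\zeta_i(y_L)$ is exponentially small, so $\sigma_i = 0$. Write $u_i = 1 + \beta_i\xi_i$.

All the following limits are in $C^\infty$, in the coordinates $\xi$. Any smooth function on $Y$ converges to a constant. For $i \in I$, we have $\ell_i/L \to \tau_i$ and $d\ell_i \to d\log|u_i|^2$. For the other components of $E$, both limits are zero. By \eqref{eq:ddc},
\[
G \longrightarrow G_\infty = \sqrt{-1}\sum_{i,j} g_{ij}\sigma_i\sigma_j\, d\xi_i \wedge d\bar\xi_j + \kappa\sum_{i \in I} d\log|u_i|^2 \wedge d^c\log|u_i|^2,
\]
where $(g_{ij})$ is a constant positive definite hermitian matrix. The form $G_\infty$ is positive, because the second sum takes care of those coordinates which are missing from the first. Each coordinate with $\tau_i<0$ splits off as a flat direct factor of $G_\infty$.

Next, $dh \to \sum_{i \in I} c_i\, d\log|u_i|^2$, where $c_i = -\chi'(\tau_i) \geq 0$. These numbers are not all zero, since $\sum\chi(\tau_i) = 1$. Moreover, $c_i>0$ implies $\tau_i<0$. Therefore,
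\[
v \longrightarrow v_\infty = \frac{2\pi}{\kappa}\sum_{i \in I} c_i\, \frac{\partial}{\partial \arg u_i}, \qquad
\theta(v) \longrightarrow \frac1\kappa\sum_{i \in I} c_i (w_i + \kappa\tau_i).
\]
The second limit is positive, and at most $\kappa^{-1}\sum c_iw_i$.

Finally, after multiplication by constants, $\Omega$ converges to $\Omega_\infty = \prod_{i \in I} u_i^{A_i-1}\, d\xi_1 \wedge \cdots \wedge d\xi_m$. This satisfies
\[
\mathcal{L}_{v_\infty}\Omega_\infty = 2\pi\sqrt{-1}\,\kappa^{-1} \Big(\sum c_iA_i\Big)\,\Omega_\infty.
\]
Hence \eqref{eq:phase} converges to $\kappa^{-1}\sum c_iA_i$, uniformly in the Lagrangian subspace. That number is greater than $\lambda\kappa^{-1}\sum c_iw_i$. So both inequalities hold for large $L$, which is a contradiction.
\end{proof}

\begin{corollary} \label{th:capacity}
Fix a large $L$. Let $U$ be a Liouville domain with nondegenerate Reeb flow. Suppose that near $\partial U$, its Liouville form, complex structure and volume form are sufficiently small perturbations of those along $S$. If $c(U)$ is finite, then $c(U) \leq m/\lambda$.
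\end{corollary}

\begin{proof}
The conclusion of Proposition \ref{th:rate} is an open condition, so it holds for $\partial U$. The mean index $\bar\mu$ of an orbit is twice the asymptotic increase of the phase per iteration. Hence, an orbit of period $T$ has $\bar\mu \geq 2\lambda T$. One always has $\mu_\CZ \geq \bar\mu - (m-1)$ \cite{SZ}. An orbit which contributes to degree $-1$ in (E) has $\mu_\CZ = m+1$, and therefore $T \leq m/\lambda$. It follows that $\HF^0_\eq(\tau) \to \HF^0_\eq(\tau')$ is injective whenever $m/\lambda<\tau<\tau'$.
\end{proof}

\section{The basic construction} \label{sec:basic}

\begin{proposition} \label{th:exists}
If $p$ is canonical, then $\ord(M_p)$ is finite.
\end{proposition}

The proof takes up this section. We begin by choosing constants. Since all log discrepancies of $p^{-1}(0)$ are positive, there is a $\gamma>0$ such that $(p^{-1}(0),\mathfrak{m}^\gamma)$ is log canonical, where $\mathfrak{m}$ is the maximal ideal. Choose an integer $d$ with $d\gamma>n$.

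Next, there is a $D$ with the following property:
\begin{equation} \label{eq:loj}
\parbox{28em}{for small $\rho$ and $0<|s| \leq \rho^D$, the set $p^{-1}(s)$ is transverse to $\{|x| = \rho\}$, and $p^{-1}(s) \cap \{|x| \leq \rho\}$ is a Milnor fibre of $p$.}
\end{equation}
Indeed, the locus where the spheres fail to be transverse to the fibres of $p$ is closed and semialgebraic. Near the origin, it meets $p^{-1}(0)$ only at $0$. The {\L}ojasiewicz inequality then shows that $|p(x)| > |x|^D$ at its nonzero points.

Choose $N > 2dD$, set $r = 2N$, and consider
\[
P(x,z) = p(x) + z_1^N + \cdots + z_r^N, \qquad X = P^{-1}(0), \qquad m = \dim X = n+r.
\]

\begin{lemma} \label{th:big}
$\ord(M_P)$ is finite.
\end{lemma}

\begin{proof}
By (C) and Lemma \ref{th:section}, applied to the subspace $x=0$, there is an $(N-1)$-semi-dilation. Since $M_P$ is $(m-1)$-connected and $m>2(N-1)$, the target of \eqref{eq:connecting} is just $H^0$. So this is an $(N-1)$-dilation.
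\end{proof}

Take a resolution of $X$ as in Section \ref{sec:reeb}, obtained by blowups, which principalizes the ideal $(z)^d + (x)$. Put
\[
W_i = \min\big(\mathrm{ord}_{E_i}(z),\, d^{-1}\mathrm{ord}_{E_i}(x)\big) > 0,
\]
where $(z)$ and $(x)$ stand for the ideals generated by the respective coordinates. Then $-\sum W_iE_i$ is relatively nef.

The hypersurface $p^{-1}(0)$ is obtained from $X$ by setting the $z_j$ to zero one at a time, and all the intermediate hypersurfaces are normal. By (F), the pair formed by $X$, the divisors $\{z_j = 0\}$ and the ideal $(x)^\gamma$ has nonnegative minimal log discrepancy at $0$. In other words,
\begin{equation} \label{eq:lct}
A_i \geq \sum_j \mathrm{ord}_{E_i}(z_j) + \gamma\, \mathrm{ord}_{E_i}(x) \geq (r + d\gamma)W_i.
\end{equation}
The point of our choices is that $r + d\gamma>m$. We can therefore find $0<\epsilon<1$ and $\lambda>0$ with
\begin{equation} \label{eq:lambda}
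\lambda < \frac{r+d\gamma}{1+\epsilon}, \qquad \frac{m}{\lambda} < (1-\epsilon)^2.
\end{equation}
By adding a small multiple of a relatively ample exceptional divisor, we get numbers $W_i \leq w_i \leq (1+\epsilon)W_i$ such that $-\sum w_iE_i$ is relatively ample. In view of \eqref{eq:lct} and \eqref{eq:lambda}, Proposition \ref{th:rate} applies to these $w_i$ and $\lambda$.

We now extend the potential $\Psi$ over the interior of a smoothing of $X$. For $\eta \geq 0$, consider the plurisubharmonic functions
\[
\varphi_\eta = \rmax\big(\log(\eta + |z|^2),\, d^{-1}\log|x|^2\big)
\]
on the ambient space. They are smooth for $\eta>0$. As $\eta \to 0$, they converge to $\varphi_0$ away from the origin. On $X$, we have $\varphi_0 = \sum W_i\ell_i + O(1)$.

The numbers $w_i - (1-\epsilon)W_i$ lie between $\epsilon w_i/2$ and $2\epsilon w_i$. Hence, on the region in \eqref{eq:psi},
\[
2\epsilon\varphi - O(1) \leq \Psi - (1-\epsilon)\varphi_0 \leq \textstyle\frac12\epsilon\varphi + O(\kappa L) + O(1).
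\]
Fix $\kappa$ sufficiently small, and then $L$ sufficiently large. It follows that $\Psi$ exceeds $(1-\epsilon)\varphi_0 - 3\epsilon aL$ by more than $2$ along $S$. Along $\{\varphi = -8aL\}$, it is smaller than that function by more than $2$.

Extend $\Psi$ and $h$ smoothly to an ambient neighbourhood of the compact region in \eqref{eq:psi}. For small $\eta>0$, put
\[
t = \textstyle\frac12\eta^{dD}, \qquad V = P^{-1}(t) \cap \bar B.
\]
Then $V$ is a Milnor fibre of $P$, and $\Psi$ is strictly plurisubharmonic where it is defined on $V$. For small $\nu>0$, set
\[
\Phi_{\mathrm{in}} = (1-\epsilon)\varphi_\eta - 3\epsilon aL + \nu(|x|^2 + |z|^2).
\]
Define $\Phi$ on $V$ to be $\Phi_{\mathrm{in}}$ on the innermost region, $\rmax(\Phi_{\mathrm{in}},\Psi)$ on the shell between $\{\varphi = -8aL\}$ and $S$, and $\Psi$ outside $S$. By the inequalities above, these pieces fit together to give a strictly plurisubharmonic function, which agrees with $\Psi$ near $\{h = -L\}$.

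Let $U \subset V$ be the region bounded by $\{h = -L\}$, with that hypersurface perturbed slightly to make the Reeb flow nondegenerate. For small $\eta$, it is a Liouville domain for $d^c\Phi$. Lemma \ref{th:big} and the observation at the start of Section \ref{sec:geometric} show that $c(U)$ is finite. By Corollary \ref{th:capacity} and \eqref{eq:lambda},
\begin{equation} \label{eq:small}
c(U) \leq m/\lambda < (1-\epsilon)^2.
\end{equation}
This holds for all sufficiently small $\eta$ and $\nu$.

Now put $K = (1-\epsilon)/\epsilon$, and consider
\[
Q = \{(x,z) \in V \,:\, |z|^2 \leq K\eta,\ |x| \leq \eta^d\}.
\]
For small $\eta$, this lies in the innermost region of $U$, and $\varphi_\eta = \log(\eta + |z|^2)$ on it. Since $N>2dD$, we have $|\sum z_j^N| \leq (K\eta)^{N/2} < t/2$ on $Q$. By \eqref{eq:loj} with $\rho = \eta^d$, projection to $z$ makes $Q$ into a bundle of Milnor fibres of $p$. On $Q$,
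\[
d^c\Phi = (1-\epsilon)\,d^c\log(\eta+|z|^2) + \nu\, d^c(|x|^2+|z|^2).
\]
After a radial change of coordinates, the first term is the standard Liouville form on the base ball. The capacity of that ball is $(1-\epsilon)K/(1+K) = (1-\epsilon)^2$.

Fix $\eta$, choose $m/\lambda<\delta'<(1-\epsilon)^2$, and take $\nu$ small. Lemma \ref{th:thin} gives an exact embedding of $F' \times B(\delta')$ into $U$, where $F'$ is a rescaled Milnor fibre of $p$. By \eqref{eq:small} and Lemma \ref{th:product}, $F'$ has finite order. This proves Proposition \ref{th:exists}.

\section{Holomorphic discs} \label{sec:discs}

\begin{proposition} \label{th:converse}
If $\ord(M_p)$ is finite, then $p$ is canonical.
\end{proposition}

Fix a Milnor ball $B$ of radius $\epsilon$, and write $M_t = p^{-1}(t) \cap \bar B$ for $0<t \leq t_0$. We will show that $\int_{M_t} |\Omega \wedge \bar\Omega|$, taken over a fixed neighbourhood of the origin, stays bounded as $t \to 0$. In the limit, $\Omega$ is then square integrable near the singular point of $p^{-1}(0)$. It therefore has no poles on a resolution, which is what it means to be canonical.

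The contact forms on $\partial M_t$ extend smoothly to $t=0$. By the arguments of Gray and Moser, all the $M_t$ embed exactly into one compact subdomain of the completion of $M_{t_0}$. So (D) gives a $\Lambda$, independent of $t$, such that each interior point of $M_t$ is the centre $f(0)$ of a proper holomorphic disc $f$ in $M_t$ of area at most $\Lambda$. If $f(s) = \sum a_js^j$, then properness and the area bound say that
\[
\textstyle\sum_j |a_j|^2 = \epsilon^2, \qquad \sum_j j|a_j|^2 \leq \Lambda.
\]
Let $\mathcal{F}$ be the set of locally uniform limits of such discs whose centres tend to $0$. It is compact by Montel's theorem. Each $f_0 \in \mathcal{F}$ lies in $p^{-1}(0)$ and satisfies $f_0(0) = 0$. The relations above show that it is not constant.

The following lemma replaces the discs near $f_0$ by a finite-dimensional family. The device is borrowed from Drinfeld's proof of the Grinberg-Kazhdan theorem on formal arcs \cite{Dr}.

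\begin{lemma} \label{th:model}
Each $f_0 \in \mathcal{F}$ has a neighbourhood $\mathcal{N}$ with the following property. There is a compact set $K \subset \C^{n+1}$, containing the centres of all our discs which lie in $\mathcal{N}$, such that $\int_{K \cap M_t} |\Omega \wedge \bar\Omega|$ is bounded for small $t$.
\end{lemma}

\begin{proof}
Since $f_0$ is not constant and the singularity is isolated, some partial derivative of $p$ does not vanish identically along $f_0$. Suppose this is $\partial_0p$. Let $e$ be the order of $\partial_0p \circ f_0$ at $0$, and choose $\rho<1$ so that this function has no other zeros in $\{|s| \leq \rho\}$. Divisibility will always refer to holomorphic functions on that closed disc.

Consider pairs $(q,b)$, where $q$ is a monic polynomial of degree $e$, and $b$ is a $\C^{n+1}$-valued polynomial of degree at most $2e$. Write $g = f_0 + b$. Let $Z$ be the set of pairs in a small closed ball around $(s^e,0)$ which satisfy
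\begin{equation} \label{eq:divide}
q \mid \partial_0p \circ g, \qquad q^2 \mid p \circ g - p(g(0)).
\end{equation}
Remainders in Weierstrass division depend holomorphically on $(q,b)$, so $Z$ is compact and semianalytic. We take the ball so small that $|\partial_0p \circ g|$ is uniformly bounded away from zero on $|s| = \rho$. By Rouch\'e's theorem, $\partial_0p \circ g$ is then $q$ times a unit. Define $\ev(q,b) = g(0)$, $K = \ev(Z)$ and $Z_t = \ev^{-1}(M_t) \subset Z$.

Suppose that $f$ is a disc in $M_t$ close to $f_0$. Let $q$ be the monic polynomial with the same zeros as $\partial_0p \circ f$ in $|s|<\rho$. Let $b$ be the remainder of $f - f_0$ on division by $sq^2$. Then $(q,b)$ is close to $(s^e,0)$, and $g \equiv f$ modulo $sq^2$. Hence $(q,b) \in Z_t$ and $\ev(q,b) = f(0)$. This gives the neighbourhood $\mathcal{N}$.

Now fix a small $t>0$, and take $n$ real tangent vectors to a $C^1$ submanifold contained in $Z_t$. Denote their $b$-components by $\dot b^1,\dots,\dot b^n$. Differentiating the second condition in \eqref{eq:divide}, and using the first, gives
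\[
\textstyle\sum_{i=1}^n (\partial_ip \circ g)\, \dot b^j_i \equiv 0 \pmod q \qquad \text{for } j = 1,\dots,n.
\]
At a zero of $q$, the point $g(s)$ lies on the smooth hypersurface $M_t$, and $\partial_0p$ vanishes there. So the functions $\partial_ip \circ g$, for $i \geq 1$, generate the unit ideal modulo $q$. It follows that $q$ divides $\det(\dot b_i^j)_{1 \leq i,j \leq n}$. Consequently,
\[
\frac{\det(\dot b_i^j(s))}{\partial_0p(g(s))}
\]
is holomorphic on $|s| \leq \rho$. On the boundary circle it is bounded by $C\prod_j|\dot b^j|$, with $C$ independent of $t$. By the maximum principle, the same bound holds at $s=0$.

Away from $\{\partial_0p = 0\}$, the value at $s=0$ is $\pm\ev^*\Omega$ applied to our vectors. That locus is a null set in $M_t$ for small $t$, since $M_t$ is connected and $\partial_0p$ does not vanish near $f_0(\rho)$. We conclude that on any $2n$-dimensional $C^1$ submanifold of $Z_t$, outside the preimage of that null set, the density $|\ev^*(\Omega \wedge \bar\Omega)|$ is at most a fixed multiple of the Euclidean volume density.

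Choose a subanalytic section $\sigma: K \to Z$ of $\ev$ \cite{DM}. Its restriction to $K \cap M_t$ is $C^1$ outside a null set. The sets $\sigma(K \cap M_t)$ form a bounded subanalytic family of dimension at most $2n$. By uniform finiteness and the Cauchy-Crofton formula, their $2n$-dimensional volumes are bounded independently of $t$ \cite{YC}. Integrating the density estimate over these sets proves the lemma.
\end{proof}

Finitely many neighbourhoods $\mathcal{N}$ cover $\mathcal{F}$. The corresponding sets $K$ cover the intersection of $\bigcup_t M_t$ with some neighbourhood of the origin. Otherwise, we would have a sequence of uncovered points tending to $0$, and discs centred at them would subconverge to an element of $\mathcal{F}$. This gives the required bound, and proves Proposition \ref{th:converse}.

Together with Proposition \ref{th:exists} and Lemma \ref{th:upper}, this establishes Theorem \ref{th:main}, except for the statements about equality.

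\section{Weighted homogeneous singularities} \label{sec:weighted}

Suppose that $p$ is weighted homogeneous. Its weights satisfy $0<q_i<1$. It is canonical precisely when $\sum q_i>1$ \cite{Re}, and we assume that throughout this section. All the indices we need are encoded in the step function
\begin{equation} \label{eq:f}
f(T) = \lfloor T \rfloor - \sum_{i=0}^n \lfloor Tq_i \rfloor, \qquad T \geq 0.
\end{equation}
It can increase only at integers. It satisfies $f(1) = 1$, and tends to $-\infty$.

The link carries a contact form with Reeb flow $x_i \mapsto e^{2\pi\sqrt{-1}\,Tq_i}x_i$. Let $\Sigma_T$ be the fixed locus at time $T>0$. If $T \notin \Z$, then $p$ vanishes on the fixed coordinate subspace, and $\Sigma_T$ is a sphere. If $T \in \Z$, then $\Sigma_T$ is the link of the restriction of $p$ to that subspace. In both cases, $\Sigma_T$ is nonempty exactly when $f$ drops at $T$, and
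\[
\dim\Sigma_T = 2(f(T^-) - f(T)) - 1,
\]
where $f(T^-)$ is the left limit. The flow rotates the normal bundle of $p^{-1}(0)$ with weight $1$. So the index of $\Sigma_T$ is
\[
\textstyle\sum_i \big(\lfloor Tq_i \rfloor + \lceil Tq_i \rceil\big) - \lfloor T \rfloor - \lceil T \rceil = n - f(T) - f(T^-).
\]
This computation is standard, see \cite{KvK} and, for related settings, \cite{LZ,GS}. By the Morse-Bott analysis in \cite[Theorem 5.4 and Appendix B]{KvK}, $C_+$ is filtered by period, and the piece belonging to $T$ has
\begin{equation} \label{eq:blocks}
\begin{aligned}
& \text{cohomology } H^{*-2f(T)}(\Sigma_T), && \text{in degrees } [2f(T),\,2f(T^-)-1]; \\
& \text{equivariant cohomology } H^{*-2f(T)-1}(\Sigma_T/S^1), && \text{in degrees } [2f(T)+1,\,2f(T^-)-1].
\end{aligned}
\end{equation}

\begin{proposition} \label{th:weighted}
$\ord(M_p) = \max_T f(T) = n - \mld(p)$.
\end{proposition}

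To get the lower bound, we add variables until degree considerations suffice. Seidel used this strategy for cubic singularities \cite[Example 2.7]{Se}.

\begin{proof}
Put $k = \max f \geq 1$. The orbits in $\Sigma_T$ have
\[
\mu^- + n - 3 = 2(n-1-f(T^-)) \geq 2(n-1-k).
\]
So (G) gives $n - \mld(p) \leq k$. In view of \eqref{eq:order}, it remains to show that there is no $(k-1)$-dilation.

Let $a$ be the smallest number with $f(a) = k$, which is a positive integer. We claim that $f \geq 0$ on $[0,a]$. For integers $s \geq 0$, one has $f(s+T) \leq f(s) + f(T)$. Suppose that $f(T)<0$ for some $0<T \leq a$, and put $s = a - \lceil T \rceil<a$. Then
\[
f(a) \leq f(s+T) + 1 \leq f(s) + f(T) + 1 \leq f(s),
\]
which contradicts the choice of $a$.

Take a large integer $b$, and put $T' = ab/(b-1)$. We can assume that $T'<\min(a+1,b)$, and that $f$ is constant on $[a,T']$. For $r = k+1$, consider the isolated singularity
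\[
P = p(x) + \textstyle\sum_{j=1}^r (z_j^a y_j + y_j^b).
\]
It is weighted homogeneous, with $z_j$ of weight $1/T'$ and $y_j$ of weight $1/b$. Its function \eqref{eq:f} is
\[
f_P(T) = f(T) - r\lfloor T/T' \rfloor - r\lfloor T/b \rfloor.
\]
By Lemma \ref{th:section}, it is enough to show that $M_P$ has no $(k-1)$-semi-dilation.

Only cochains of degrees $-1,1,\dots,2k-3$ enter into the degree $-1$ part of $F^{k-1}$. We look at \eqref{eq:blocks} in three ranges.
\begin{itemize}
\item For $T>T'$, the cohomology lies in degrees at most $2(k-r)-1 = -3$.
\item For $T = T'$, the fixed locus is the sphere $S^{2r-1}$ in the $z$-variables. Its cohomology lies in degrees $2(k-r)$ and $2k-1$.
\item For $T<T'$, we have $f_P(T) = f(T) \geq 0$. So the equivariant cohomology lies in degrees at least $1$.
\end{itemize}
Let $C_+' \subset C_+$ be the part with periods less than $T'$. The first two observations show that $H^{-1}(F^{k-1}(C_+/C_+')) = 0$. So every $x \in H^{-1}(F^{k-1}C_+)$ comes from $C_+'$. By the third observation, $x$ becomes zero in $H^{-1}(C_+[u^{-1}])$. Hence $\partial x$ becomes zero in $H^0(C_0[u^{-1}])$. But $H^0(F^{k-1}C_0)$ injects into that group, and therefore $\partial x = 0$.
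\end{proof}

\begin{example}
The Milnor fibre of $x_0^{a_0} + \cdots + x_n^{a_n}$, with all $a_i \geq 2$, has finite order exactly when $\sum 1/a_i>1$. Its order is then the maximum of $T - \sum_i \lfloor T/a_i \rfloor$ over integers $T \geq 0$.
\end{example}

\section{Compound Du Val singularities} \label{sec:cdv}

We now return to general $p$. The following is a familiar piece of the classification of singularities.

\begin{lemma} \label{th:classify}
If $p$ is not compound Du Val, there are coordinates in which all its monomials have weight $\geq 1$ for one of the systems
\begin{equation} \label{eq:three}
\textstyle (\frac13,\dots,\frac13), \qquad (\frac12,\frac14,\dots,\frac14), \qquad (\frac12,\frac13,\frac16,\dots,\frac16).
\end{equation}
\end{lemma}

\begin{proof}
If the Hessian has rank at least $2$, a general section is of type $A$. If it is zero, we are in the first case of \eqref{eq:three}. Otherwise $p = x_0^2 + g(x_1,\dots,x_n)$, with $g \in \mathfrak{m}^3$. If $g \in \mathfrak{m}^4$, we are in the second case. If the cubic part of $g$ is nonzero and not a cube, a general plane section of $g$ is of type $D$.

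In the remaining situation, we can write $g = x_1^3 + \alpha x_1 + \beta$, where $\alpha \in \mathfrak{m}^3$ and $\beta \in \mathfrak{m}^4$ depend only on $x_2,\dots,x_n$. Restricting those variables to a general line gives a singularity of type $E$, unless $\alpha \in \mathfrak{m}^4$ and $\beta \in \mathfrak{m}^6$. That is the third case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cdv}]
Suppose that $p$ is compound Du Val. Choose coordinates so that $x_3 = \cdots = x_n = 0$ cuts out a Du Val surface, whose minimal log discrepancy is $1$. Each of these $n-2$ coordinates vanishes along every divisor over the origin. Applying (F) in the ambient space gives $\mld(p) \geq 1 + (n-2)$. So $p$ is canonical, and \eqref{eq:order} gives $\ord(M_p) \leq 1$.

Suppose that $p$ is not compound Du Val. Each system in \eqref{eq:three} admits a Brieskorn singularity. By Lemmas \ref{th:classify} and \ref{th:embed}(ii), $\ord(M_p) \geq \ord(M_g)$ for an isolated singularity $g$ which is weighted homogeneous for one of them. The function \eqref{eq:f} takes the value $2$ at $T = 2$, $3$ and $5$, respectively. If $g$ is canonical, Proposition \ref{th:weighted} gives $\ord(M_g) \geq 2$. If not, Proposition \ref{th:converse} gives $\ord(M_g) = \infty$.
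\end{proof}

We can also finish the proof of Theorem \ref{th:main}. The weighted homogeneous case is Proposition \ref{th:weighted}. Any Milnor fibre contains a Lagrangian sphere, so it has nonzero symplectic cohomology, and its order is at least $1$. This gives equality in \eqref{eq:order} when $n - \mld(p) \leq 1$. When $n - \mld(p) = 2$, the argument above shows that $p$ is not compound Du Val, and then that the order is at least $2$.

\begin{example}
Take a surface singularity of type $A$, $D$ or $E$, and $\K = \C$. Its vanishing cycles $L_i$ intersect according to the Dynkin diagram. Fix a dilation. Since the diagram is a tree, we can choose gradings and equivariant structures so that, for each edge, $\HF^*(L_i,L_j)$ lies in degree $1$ and has weight $\frac12$. By Poincar\'e duality \cite[Section 4]{SS}, the same then holds for $\HF^*(L_j,L_i)$. Hence
\[
L_i \bullet_q L_j = \begin{cases} 1+q & i=j, \\ -q^{1/2} & i,j \text{ adjacent}, \\ 0 & \text{otherwise.} \end{cases}
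\]
Formula \eqref{eq:pl} now computes the $q$-intersection numbers of all spheres obtained from the $L_i$ by Dehn twists along them. In type $A$, this is the two-dimensional counterpart of \cite[Example 7.4]{SS}.
\end{example}

\begin{remark}
For an arbitrary $p$, Lemma \ref{th:embed}(ii) bounds $\ord(M_p)$ from below by the supremum of \eqref{eq:f}, for any system of weights to which that lemma applies. We do not know that the minimal log discrepancy can always be detected in this way. That is why equality in \eqref{eq:order} remains open when $n - \mld(p) \geq 3$ and $p$ is not weighted homogeneous. The assumption on $\K$ cannot simply be dropped, since $T^*S^2$ has no dilation in characteristic $2$ \cite[Example 6.4]{SS}.
\end{remark}

\end{document}
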